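\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}
\newcommand{\oo}{\mathfrak{o}}\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fL}{\mathfrak{L}}\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fR}{\mathfrak{R}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\x}{\mathbf{x}}\newcommand{\y}{\mathbf{y}}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
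\DeclareMathOperator{\M}{M}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{On the characters of compact linear groups over local fields of large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
A profinite group $\Delta$ is called {\bf FAb} if each of its open subgroups has finite abelianization. For a virtually pro-$p$ group this is equivalent to having finitely many irreducible characters of each degree, and we can then form the series
$$\zeta_\Delta(s)=\sum_{\chi\in\Irr(\Delta)}\chi(1)^{-s}.$$
Jaikin-Zapirain \cite{J1} showed that it is rational in $p^{-s}$ when $\Delta$ is a $p$-adic analytic pro-$p$ group and either $p>2$ or $\Delta$ is uniform. Compact $p$-adic analytic groups were covered in \cite{J2} for odd $p$, and by Stasinski and Zordan \cite{SZ} for all $p$. Larsen and Lubotzky \cite[Problem 6.2]{LL} asked about positive characteristic, where the orbit method is not available; see also \cite[\S1.3]{SZ}. There rationality was known for $\SL_2(\F_q[[t]])$ with $q$ odd \cite[Theorem 7.5]{J2} and for $\SL_3$ and $\mathrm{SU}_3$ with $p>3$ \cite{OPS}.

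Here we answer this question for all large primes. Let $K$ be a non-archimedean local field of any characteristic, with ring of integers $\oo$, uniformizer $\pi$, and residue field $\F$ of order $q$ and characteristic $p$. An algebraic subgroup $G$ of $\GL_n$ has {\bf degree at most $\delta$} if $G(\bar K)$ is the zero set in $\GL_n(\bar K)$ of polynomials over $K$ of degree at most $\delta$ in the matrix entries.

\begin{theorem}\label{main}
For all $n$ and $\delta$ there is $p_0$ with the following property. Let $p>p_0$, let $G\le\GL_n$ have degree at most $\delta$, and let $\Delta$ be a FAb compact open subgroup of $G(K)$. Then
$$\zeta_\Delta(s)=\sum_{i=1}^t n_i^{-s}R_i(q^{-s})$$
for some positive integers $n_i$ and some $R_i\in\Q(T)$. If $\Delta$ is a pro-$p$ group, then $\zeta_\Delta(s)$ is a rational function in $p^{-s}$.
\end{theorem}

The bound does not depend on $K$ or on $\Delta$. For semisimple groups it depends only on the dimension.

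\begin{corollary}\label{semisimple}
For every $d$ there is $p_0$ such that, if $p>p_0$, the conclusion of Theorem \ref{main} holds for every compact open subgroup of every semisimple group of dimension at most $d$ over $K$.
\end{corollary}

The proof compares $K$ with the unramified $p$-adic field that has the same residue field. The comparison also gives exact equalities.

\begin{theorem}\label{main2}
Let $\oo$ and $\oo'$ be compact discrete valuation rings with uniformizers $\pi,\pi'$ and isomorphic residue fields of characteristic $p$.
\begin{enumerate}
\item Let $\cG$ be an affine group scheme of finite type over $\Z$. If $p>p_0(\cG)$, then
$$\CC[\cG(\oo/\pi^r)]\cong\CC[\cG(\oo'/\pi'^r)]\quad\text{for all }r\ge1.$$
In particular $\zeta_{\cG(\oo)}=\zeta_{\cG(\oo')}$ whenever one of the two is defined.
\item If $p>p_0(n)$, then for all $r_1,\dots,r_n\ge1$ the groups $\Aut_\oo(\bigoplus_i\oo/\pi^{r_i})$ and $\Aut_{\oo'}(\bigoplus_i\oo'/\pi'^{r_i})$ have isomorphic complex group algebras.
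\end{enumerate}
\end{theorem}

Onn \cite{On} conjectured (2) for all $p$. It was known in rank two \cite{On}, for $\GL_n(\oo/\pi^2)$ \cite{Si}, and for $\GL_3(\oo/\pi^r)$ with $p>3$ \cite{OPS}, the last extending \cite{AKOV}. Hadas \cite{Ha} proved (1) for $\F[[t]]$ and the Witt vectors of $\F$, with a bound on $p$ that depends on $r$. For rationality it is essential that one bound serves for all $r$.

We also extend \cite[Theorem 1.2]{J1}. Put $\Gamma=G(K)\cap\GL_n(\oo)$ and $\Gamma^m=\Gamma\cap(1+\pi^m\M_n(\oo))$.

\begin{theorem}\label{main3}
Let $G\le \GL_n$ have degree at most $\delta$, let $p>p_0(n,\delta)$ and let $m\ge1$. Then all character degrees of $\Gamma^m$ are powers of $q$. If $\Gamma^m$ is FAb and $g\in\Gamma^m$, then $\sum_{\theta\in\Irr(\Gamma^m)}\theta(g)\theta(1)^{-s}$ is a rational function in $q^{-s}$.
\end{theorem}

Some primes must be excluded in Theorem \ref{main2}(1). It fails for $\SL_2$ at $p=2$ \cite{HS}. Moreover, for any prime $p$ the law $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+pxy')$ is commutative over $\F_p[t]/(t^2)$ but not over $\Z/p^2$. We do not know whether Theorems \ref{main} and \ref{main2}(2) hold for the small primes, and we do not compute $p_0$. Nor do we treat $\F_p[[t]]$-analytic groups that are not open in an algebraic group.

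The starting point is Frobenius's formula, which expresses $\sum\chi(1)^{2-2j}$ through the number of solutions of $[x_1,y_1]\cdots[x_j,y_j]=1$. It was applied to these zeta functions in \cite{AA}, and comparing two groups through finitely many such numbers is close to the approach of \cite{Ha}. For fixed $j$ these numbers do not depend on the characteristic of $K$ once $p$ is large, but the bound on $p$ may grow with $j$. We show that boundedly many $j$ suffice, provided that the right-hand side $1$ is replaced by a variable and the $x_i,y_i$ are confined to prescribed cosets.

Section \ref{orbits} contains the facts that we need in characteristic zero, and Section \ref{integr} the tools for changing the field. Congruence subgroups and Theorem \ref{main3} are treated in Section \ref{congr}. In Section \ref{triples} we describe character triples by products of boundedly many commutators. The remaining results are proved in Section \ref{final}.

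All characters are continuous and complex. We write $[x,y]=xyx^{-1}y^{-1}$ in groups. For a Lie ring $\fL$, $\gamma_j(\fL)$ is the lower central series and $[\fa,_j\fL]=[\fa,\fL,\dots,\fL]$ with $j$ copies of $\fL$. From Section \ref{congr} on, ``large $p$'' means larger than a bound depending only on $n$ and $\delta$, unless we say otherwise.

\section{Characters and coadjoint orbits in characteristic zero}\label{orbits}
Throughout this section $K/\Q_p$ is unramified, $c=2n^2$ and $p\ge c+3$. A Lie lattice is a Lie algebra over $\oo$ that is free of finite rank. We call it {\bf $c$-potent} if $\gamma_{c+1}(\fL)\subseteq p\fL$.

By Lazard's estimate \cite[Ch.~II, \S8]{Bo}, the part of degree $\ell$ of the Hausdorff series is a $\Z_p$-combination of Lie monomials divided by $p^{\lfloor(\ell-1)/(p-1)\rfloor}$. The same then holds for the logarithm of any product of exponentials. So the Hausdorff series turns a $c$-potent lattice $\fL$ into a torsion-free pro-$p$ group $\exp\fL$. Note that
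\begin{equation}\label{floor}
\lfloor(\ell-1)/(p-1)\rfloor\le\lfloor(\ell-3)/c\rfloor\qquad(\ell\ge3).
\end{equation}

\begin{lemma}\label{lie}
Let $\fL$ be $c$-potent and let $\fa$ be an ideal with $[\fa,_c\fL]\subseteq p\fa$.
\begin{enumerate}
\item $\exp\fa$ is a normal subgroup, and $\exp(X)\exp(\fa)=\exp(X+\fa)$ for $X\in\fL$.
\item $\exp X$ fixes $w\in\Hom_\oo(\fa,K/\oo)$ if and only if $w([X,\fa])=0$.
\item If $Z_1,\dots,Z_u$ span $\fL$ over $\oo$, then every element of the derived subgroup of $\exp\fL$ has the form $[\exp Z_1,y_1]\cdots[\exp Z_u,y_u]$ with $y_i\in\exp\fL$.
\end{enumerate}
\end{lemma}
\begin{proof}
A monomial of degree $\ell$ involving an element of $\fa$ lies in $p^{\lfloor(\ell-1)/c\rfloor}\fa$. So for $Y\in\fa$ the elements $\log(e^Xe^Y)-X$, $\log(e^{-X}e^{X+Y})$ and $\log(e^Xe^Ye^{-X})$ lie in $\fa$. This gives (1).

We have $e^{\ad X}-1=\ad X\,(1+\ad X\cdot A)$, where $A=\sum_{i\ge1}(\ad X)^{i-1}/(i+1)!$ preserves $\fa$ by (\ref{floor}). Since $\ad X$ is topologically nilpotent, the second factor is an automorphism of $\fa$. This gives (2).

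For (3) we use successive approximation. Put $\gamma_j=\gamma_j(\fL)$ and $L_j=\exp\gamma_j$. Then $\gamma_{j+c}\subseteq p\gamma_j$. By (\ref{floor}), for $Z\in\fL$ and $Y,Y'\in\gamma_j$,
$$\log(e^Ye^{Y'})\equiv Y+Y'\pmod{\gamma_{j+1}},\qquad \log[e^Z,e^Y]\equiv[Z,Y]\pmod{\gamma_{j+2}}.$$
Thus $(L_j)$ is a central series with factors $\gamma_j/\gamma_{j+1}$ and trivial intersection. As the bracket is $\oo$-bilinear, $\gamma_{j+1}=\sum_i[Z_i,\gamma_j]$. So every element of $L_{j+1}/L_{j+2}$ is of the form $\prod_i[e^{Z_i},y_i']$ with $y_i'\in L_j$. Also $[e^{Z_i},y_iy_i']\equiv[e^{Z_i},y_i][e^{Z_i},y_i']$ modulo $L_{j+2}$. By induction every element of $L_2$ has the required form modulo each $L_j$, and compactness finishes the proof.
\end{proof}

The proof shows that the $(p-1)$th term of the lower central series of $\exp\fL$ consists of $p$th powers, so this group is potent. Put $\psi(x)=e^{2\pi i\operatorname{Tr}_{K/\Q_p}x}$. Then $w\mapsto\psi\circ w$ identifies $\Hom_\oo(\fL,K/\oo)$ with the character group of $(\fL,+)$. We use the orbit method of Howe \cite{Ho} in the form proved by Gonz\'alez-S\'anchez \cite{GS} for finitely generated torsion-free potent groups; see also \cite[\S4]{KK}.

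\begin{theorem}\label{kirillov}
Let $\fL$ be $c$-potent. The irreducible characters of $\exp\fL$ correspond bijectively to its orbits $\Omega$ on $\Hom_\oo(\fL,K/\oo)$, the character of $\Omega$ being
$$\exp X\mapsto|\Omega|^{-1/2}\sum_{w\in\Omega}\psi(w(X)).$$
\end{theorem}

Now let $G\le\GL_n$ be an algebraic group over $K$. Put $\fg=\Lie(G)\cap\M_n(\oo)$, $\fn=p^m\fg$ and $N=\Gamma^m$. For $h\in\GL_n(\F)$ define
\begin{equation}\label{Ph}
P_h=\{x\in\Gamma\mid h^{-1}\bar xh\text{ is upper unitriangular}\},
\end{equation}
where the bar denotes reduction modulo $\pi$. Let $\fp_h$ be the set of $X\in\fg$ with $h^{-1}\bar Xh$ strictly upper triangular. A product of $n$ matrices with such a reduction is divisible by $p$, and $p>n+1$. So the matrix exponential and logarithm converge, and they give $P_h=\exp\fp_h$ and $N=\exp\fn$.

Let $\fL$ be a Lie sublattice of $\fp_h$ and $\fa$ an ideal of $\fL$. Then $\fL$ acts nilpotently on $\fa/p\fa$, which has dimension at most $n^2$. Hence
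\begin{equation}\label{nilp}
[\fa,_{n^2}\fL]\subseteq p\fa.
\end{equation}
For sublattices of $\fp_h\times\fp_h$ the same holds with $c$ in place of $n^2$. Thus Lemma \ref{lie} and Theorem \ref{kirillov} apply to all of these lattices.

For $w\in\Hom_\oo(\fn,K/\oo)$ let $\theta_w\in\Irr(N)$ be the character of its orbit, and put $\Rad(w)=\{X\in\fn\mid w([X,\fn])=0\}$. The character $\theta_w$ is trivial on $\Gamma^r$ if and only if $w(p^r\fg)=0$. By Lemma \ref{lie}, $\theta_w(1)^2=|\fn:\Rad(w)|$. The next lemma is a variant of \cite[Proposition 1.2]{Ho} and \cite[Theorem 5.2]{J1}.

\begin{lemma}\label{lift}
Let $\fn\subseteq\Lambda\subseteq\fp_h$ be a Lie sublattice. Put $\fs=\{Y\in\Lambda\mid w([Y,\fn])=0\}$ and $S=\exp\fs$.
\begin{enumerate}
\item The stabilizer of $\theta_w$ in $\exp\Lambda$ is $SN=\exp(\fs+\fn)$.
\item If $\Theta$ affords $\theta_w$, there is a representation $\rho$ of $S$ on the same space with $\rho(s)\Theta(u)\rho(s)^{-1}=\Theta(sus^{-1})$ for $s\in S$, $u\in N$.
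\end{enumerate}
\end{lemma}
\begin{proof}
By the Jacobi identity $\fs$ is a Lie sublattice. By Lemma \ref{lie}, $S$ is the stabilizer of $w$, and (1) follows.

Let $\fL=\{(X+Y,Y)\mid X\in\fn,\ Y\in\fs\}$. Then $\exp\fL=\{(us,s)\mid u\in N,\ s\in S\}$ is the semidirect product $N\rtimes S$. Define $\omega(X+Y,Y)=w(X)$. This functional is fixed by the elements $(s,s)$. It is also fixed by $\exp\Rad(w)\times1$, because $\omega$ vanishes on $[\Rad(w)\times0,\fL]$. So restriction to $\fn\times 0$ maps the orbit of $\omega$ bijectively onto the $N$-orbit of $w$. By Theorem \ref{kirillov}, $\Theta$ extends to $N\rtimes S$. Let $\rho$ be the restriction of the extension to $S$.
\end{proof}

\section{Integration over local fields}\label{integr}
In this section $K$ runs over all local fields with a chosen uniformizer. We use the language of Denef and Pas. It has the ring language on $K$ and on $\F$, the Presburger language on $\Z$, the valuation $\ord$, and the angular component $\ac(x)=\overline{x\pi^{-\ord x}}$, with $\ac(0)=0$. {\bf Definable} means given by one formula for all $K$. Haar measure is normalized so that $\oo$ has volume $1$.

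For a finite set $\cP$ of polynomials over $\Z$ and a tuple $x$ over $K$, let $\tau_\cP(x)$ be the list of pairs $(\ord P(x),\ac P(x))$, $P\in\cP$. We record $(0,0)$ when $P(x)=0$. Below, $x,\xi,z$ are tuples of variables in $K,\F,\Z$ respectively.

\begin{theorem}\label{motivic}
The following hold for all $K$ whose residue characteristic exceeds a bound depending on the formula.
\begin{enumerate}
\item {\rm(Pas \cite{Pa})} A formula in $(x,\xi,z)$ is equivalent to a fixed Boolean combination of ring formulas in $\xi$ and the $\ac P(x)$, and Presburger formulas in $z$ and the $\ord P(x)$. Here $P$ runs over a fixed finite set $\cP$.
\item {\rm(Cluckers and Loeser \cite{CL1,CL2}; see also \cite{CGH})} The volume of a definable subset of $\oo^t$ with parameters $u=(x,\xi,z)$ is a fixed finite sum of terms
$$|Y_u|\;q^{\alpha(u)}\beta_1(u)\cdots\beta_l(u)\prod_i(1-q^{-a_i})^{-1}.$$
Here $Y_u\subseteq\F^v$ is a definable family, $\alpha$ and the $\beta_i$ are definable $\Z$-valued functions, and the $a_i$ are positive integers.
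\end{enumerate}
\end{theorem}

We need a larger class of functions, which keeps only the independence of the field.

\begin{defn}
A family of functions $\varphi_K(x,\xi,z)$, with values in any set, is {\bf transferable} if there are $\cP$ and $p_0$ such that
$$\varphi_K(x,\xi,z)=\varphi_{K'}(x',\xi,z)$$
whenever $K$ and $K'$ have the same residue field, $p>p_0$ and $\tau_\cP(x)=\tau_\cP(x')$. A condition is transferable if its truth value is.
\end{defn}

By Theorem \ref{motivic}, definable conditions and volumes of definable sets are transferable. An arbitrary function of $\F,\xi,z$ and of the values of finitely many transferable functions is again transferable. Sums and quantifiers over variables in $\F$ or $\Z$ clearly preserve transferability.

\begin{lemma}\label{transfer}
\begin{enumerate}
\item Fix $\cP$. If $K$ and $K'$ have the same residue field, of large enough characteristic, then $\tau_\cP$ takes the same values over $K$ as over $K'$.
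\item Quantifiers over $K$ preserve transferable conditions.
\item If $\varphi(x,y,\xi,z)$ is transferable, complex valued and bounded in $y\in\oo^t$, then $\int_{\oo^t}\varphi\,dy$ is transferable.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cP$ be a set of polynomials in $(x,y)$. The condition $\exists y\ \tau_\cP(x,y)=\sigma$ is definable in $(x,\sigma)$. So it is transferable, and so is the volume of $\{y\in\oo^t\mid\tau_\cP(x,y)=\sigma\}$. Taking $x$ empty gives (1). In (2) and (3), choose $\cP$ so that the given function depends on $(x,y)$ only through $\sigma=\tau_\cP(x,y)$. A quantifier over $y$ is then a quantifier over the values $\sigma$ that occur. The integral is a sum over $\sigma$, weighted by the volumes above.
\end{proof}

\begin{lemma}\label{few}
Let $V(u,k)$ be the volume of a definable subset of $\oo^t$ with parameters $u$ and $k\in\Z$. There are an integer $M_0$ and non-zero real polynomials $D_q(T)$ with the following property for large enough $p$. If $Z_u(T)=\sum_kV(u,k)T^k$ is a polynomial, then $D_q(T)Z_u(T)$ has at most $M_0$ non-zero terms.
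\end{lemma}
\begin{proof}
Fix $K$ and $u$. By Theorem \ref{motivic}(1), the formulas in Theorem \ref{motivic}(2) involve $k$ only through finitely many Presburger formulas, whose remaining parameters are now fixed integers. Apply Presburger cell decomposition \cite{Cl}. We obtain positive integers $C,R$ and a finite set $B\subset\Q$, all independent of $K$ and $u$, and a partition of $\Z$ into at most $C$ intervals. On the intersection of an interval with a class modulo $R$, the sets $Y_{u,k}$ are constant and the functions $\alpha,\beta_i$ are affine in $k$ with slopes in $B$.

On such a set $V(u,k)=\sum_{b\in B}A_b(k)q^{bk}$, where the $A_b$ are polynomials of degree less than a fixed number $E$. Put $D_q(T)=\prod_{b\in B}(1-q^{bR}T^R)^E$. The coefficient of $T^k$ in $D_qZ_u$ vanishes whenever $k-\deg D_q$ and $k$ lie in the same interval. So we can take $M_0=CRE|B|$.
\end{proof}

\section{The congruence case}\label{congr}
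Fix $n$ and $\delta$. A group of degree at most $\delta$ is given by a tuple $a$ of fixed length over $K$, namely the coefficients of its equations. By quantifier elimination for algebraically closed fields, it is a definable condition on $a$ that these equations define a subgroup of $\GL_n(\bar K)$. We consider only such $a$. Let $K^\sharp$ be the unramified $p$-adic field with residue field $\F$ and uniformizer $p$.

Let $1\le m\le r$, $N=\Gamma^m$ and $\bar N=N/\Gamma^r$. For $\varphi\in\CC[\Gamma/\Gamma^r]\subseteq\CC[\GL_n(\oo/\pi^r)]$ and $g\in\GL_n(\oo)$, let $\varphi(g)$ be the coefficient in $\varphi$ of the image of $g$. A family of such elements is called transferable if $\varphi(g)$ is a transferable function of $g$ and the parameters. A sum over $\GL_n(\oo/\pi^r)$ is $q^{rn^2}$ times an integral over $\GL_n(\oo)$. So by Lemma \ref{transfer}, products of transferable elements are transferable, and equality between them is a transferable condition.

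For $x,y\in\Gamma$ put
$$f(x,y)=|\bar N|^{-2}\sum_{u,v\in\bar N}[xu,yv]\in\CC[\Gamma/\Gamma^r],\qquad f=f(1,1).$$
These elements are transferable in $(a,m,r,x,y)$. Let $e_\theta\in\CC[\bar N]$ be the central idempotent of $\theta\in\Irr(\bar N)$. Frobenius's formula (a special case of Lemma \ref{comm} below) says that
$$f=\sum_\theta\theta(1)^{-2}e_\theta.$$
Put $e_k=\sum_{\theta(1)=q^k}e_\theta$. We first show that over $K^\sharp$ boundedly many powers of $f$ determine every $e_k$, point by point.

\begin{lemma}\label{descartes}
There is $M=M(n)$ such that for large $p$ and $K=K^\sharp$ the following holds. If two tuples $(a,m,r,g)$ give the same vector
$$\Phi=(f(g),f^2(g),\dots,f^M(g)),$$
then they give the same value of $e_k(g)$ for every $k$. If $\Phi=0$, all these values are $0$.
\end{lemma}
\begin{proof}
Let $b_1,\dots,b_{n^2}$ be a basis of $\fg$, padded with zeros. For $B\in\M_n(\oo)$ put $w_B(X)=p^{-r}\tr(BX)+\oo$. As $\fg$ is a direct summand of $\M_n(\oo)$, the map $B\mapsto w_B$ is a homomorphism onto $\Hom_\oo(\fn/p^r\fg,K/\oo)$. Let $\epsilon_i$ be the valuations of the elementary divisors of the alternating matrix $(\tr(B[b_i,b_j]))_{i,j}$. They occur in pairs, and they can be read off from the minors. We have $|\fn:\Rad(w_B)|=q^{2\kappa(B)}$, where
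$$2\kappa(B)=\sum_i\max(0,r-2m-\epsilon_i).$$
So all character degrees of $\bar N$ are powers of $q$, and $\kappa$ is a definable function of $B$, $m$, $r$ and the $b_i$.

Put $Z(T)=\sum_ke_k(g)T^k$. Then $f^j(g)=Z(q^{-2j})$. If the image of $g$ is not in $\bar N$, then $Z=0$. Otherwise we may assume that $g=\exp X$ with $X\in\fn$, and Theorem \ref{kirillov} gives
$$e_k(g)=\int_{\kappa(B)=k}\psi(-p^{-r}\tr(BX))\,dB.$$
As in \cite[Section 4]{J1}, we average over multiplication of $B$ by units. This gives $e_k(g)=V_0-V_1/(q-1)$, where $V_0$ and $V_1$ are the volumes of the sets of $B$ with $\kappa(B)=k$ and, respectively, $\ord\tr(BX)\ge r$ and $\ord\tr(BX)=r-1$.

These sets belong to one definable family, which depends only on $n$. Its parameters are $(b_i),X,m,r,k$ and the index $0$ or $1$. By Lemma \ref{few}, the real polynomial $D_qZ$ has at most $2M_0$ terms. Take $M=4M_0$. If $Z$ and $Z'$ give the same $\Phi$, then $D_q(Z-Z')$ has at most $M$ terms and at least $M$ positive roots. By Descartes' rule of signs it is zero. The same argument applies with $Z'=0$.
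\end{proof}

\begin{theorem}\label{idem}
For large $p$ and any $K$, the character degrees of $\bar N$ are powers of $q$. The element $e_k$ is transferable in $(a,m,r,k)$.
\end{theorem}
\begin{proof}
The vector $\Phi$ is a transferable function of $(a,m,r,g)$. By Lemma \ref{transfer}(1), each value that it takes over $K$ is also taken over $K^\sharp$. Define $E_k(g)$ to be the value of $e_k$ at any tuple over $K^\sharp$ with the same $\Phi$. This is well defined by Lemma \ref{descartes}. It is a function of $\F$, $k$ and $\Phi$, so it is transferable. Since $\Phi$ depends only on $g$ modulo $\pi^r$ and vanishes outside $\bar N$, we have $E_k\in\CC[\bar N]$.

Consider the following condition on $(a,m,r)$:
$$fE_k=q^{-2k}E_k\ \text{ for all }k\ge0,\qquad E_k=0\ \text{ for all }k>rn^2,\qquad\sum_{k=0}^{rn^2}E_k=1.$$
It is transferable. It always holds over $K^\sharp$, where $E_k=e_k$. By Lemma \ref{transfer}(1) it always holds over $K$.

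The first equation shows that $e_\theta E_k=0$ unless $\theta(1)=q^k$. The last then shows that each $\theta$ has degree $q^k$ for some $k$, and that $e_\theta E_k=e_\theta$ for this $k$. Hence $E_k=e_k$ over $K$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The first assertion is contained in Theorem \ref{idem}. The sum of $\theta(g)$ over the $\theta\in\Irr(\bar N)$ of degree $q^k$ equals $q^{-k}|\bar N|\,\overline{e_k(g)}$, so it is transferable. By Lemma \ref{transfer}(1) there are $a^\sharp$ and $g^\sharp\in N^\sharp$ over $K^\sharp$ for which these sums, both at $g$ and at $1$, are the same as over $K$ for all $r$ and $k$.

Let $r\to\infty$. The sums at $1$ show that the uniform group $N^\sharp$ is FAb. The sums at $g$ show that our series equals the one for $(N^\sharp,g^\sharp)$. For a FAb uniform group with $p\ge5$, that series is rational in $p^{-s}$ by \cite[Theorem 1.2]{J1}. Being a power series in $q^{-s}$, it is rational in $q^{-s}$.
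\end{proof}

\section{Character triples and commutators}\label{triples}
We keep the notation of the previous section, with $K$ arbitrary. Let $\theta\in\Irr(\bar N)$ be afforded by $\Theta$, and let $I_\theta$ be its stabilizer in $\Gamma$. Identify $e_\theta\CC[\bar N]$ with a matrix algebra by means of $\Theta$.

For $x\in I_\theta$ choose an invertible $t_x\in e_\theta\CC[\bar N]$ with $t_x\Theta(u)t_x^{-1}=\Theta(xux^{-1})$ for $u\in N$, and put $\tilde x=t_x^{-1}x$. Then $\tilde x$ centralizes $e_\theta\CC[\bar N]$, and up to a scalar it depends only on $xN$. The non-zero multiples of the elements $\tilde x$ form a central extension $\tilde I_\theta$ of $I_\theta/N$ by $\CC^*$. Its class $\alpha_\theta\in H^2(I_\theta/N,\CC^*)$ is, up to inversion, the usual class of the character triple $(I_\theta,N,\theta)$; see \cite[Chapter 11]{Is}. For a prime $l\ne p$, $\theta$ extends to the preimage of a Sylow $l$-subgroup of $I_\theta/N$ by \cite[Corollary 8.16]{Is}. Hence the order of $\alpha_\theta$ is a power of $p$.

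A {\bf word of length $j$} is a tuple $\x=(x_1,y_1,\dots,x_j,y_j)$ in $\Gamma$. Put $f_\x=f(x_1,y_1)\cdots f(x_j,y_j)$. This element depends only on the image of $\x$ in $\Gamma/N$, so we also allow words in $\Gamma/N$. It is supported on the coset $\prod_i[x_i,y_i]N$, and its coefficients have sum $1$.

\begin{lemma}\label{comm}
If all entries of $\x$ fix $\theta$, then $f_\x e_\theta=\theta(1)^{-2j}\prod_i[\tilde x_i,\tilde y_i]$. Otherwise $f_\x e_\theta=0$.
\end{lemma}
\begin{proof}
Each $f(x,y)$ commutes with $N$, so we may assume that $j=1$. For $z\in\Gamma$ let $A(z)$ be the average of $vzv^{-1}$ over $v\in\bar N$. It commutes with $N$ and is supported on $zN$. So $A(z)e_\phi=0$ unless $z$ fixes $\phi\in\Irr(\bar N)$.

Define $\phi$ by $y^{-1}e_\theta=e_\phi y^{-1}$, and suppose that $f(x,y)e_\theta\ne0$. The element $f(x,y)$ is the average over $u$ of $xuy\,A(u^{-1}x^{-1})\,y^{-1}$, so $x$ fixes $\phi$. It is also the average over $v$ of $x\,A(yv)\,x^{-1}v^{-1}y^{-1}$, so $y$ fixes $\phi$. Hence $\phi=\theta$ and $x,y\in I_\theta$.

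Now let $x,y\in I_\theta$. Then $[xu,yv]e_\theta=[\tilde x,\tilde y]\,[t_x\Theta(u),t_y\Theta(v)]$. By Schur's lemma, the average of the last commutator over $u$ is $\theta(1)^{-1}\tr(t_y\Theta(v))\Theta(v)^{-1}t_y^{-1}$. By the orthogonality relations, the average of this over $v$ is $\theta(1)^{-2}$.
\end{proof}

We now shorten words in the pro-$p$ groups $P_h$, defined by (\ref{Ph}) for any $K$.

\begin{lemma}\label{shorten}
Let $p$ be large. For every word $\x$ of length $n^2+1$ in $P_h$ there is a word $\x'$ of length $n^2$ in $P_h$ with $f_\x=f_{\x'}f$.
\end{lemma}
\begin{proof}
The assertion is a transferable condition on $(a,m,r,h)$. By Lemma \ref{transfer}(1) we may assume that $K=K^\sharp$.

Let $\Lambda\subseteq\fp_h$ be the Lie sublattice generated by $\fn$ and the logarithms of the entries of $\x$. Put $J=\exp\Lambda$. Choose $X_1,\dots,X_{n^2}$ spanning $\Lambda$ and put $g_l=\exp X_l$. By Lemma \ref{lift}(1), the logarithm of $I_\theta\cap P_h$ is a Lie sublattice containing $\fn$. So it is equivalent for $\theta$ to be fixed by the entries of $\x$, by $J$, or by all the $g_l$.

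Let $\theta_1,\dots,\theta_t$ be the $J$-invariant characters in $\Irr(\bar N)$. We look for $\x'=(g_1,g_1',\dots,g_{n^2},g'_{n^2})$ with $g_l'\in J$. By Lemma \ref{comm} it is enough to arrange that
\begin{equation}\label{goal}
\prod_i[\tilde x_i,\tilde y_i]=\prod_{l=1}^{n^2}[\tilde g_l,\tilde g_l']\quad\text{in }\tilde I_{\theta_\nu}\text{ for all }\nu=1,\dots,t.
\end{equation}
Write $\theta_\nu=\theta_{w_\nu}$, and let $\fs_\nu\subseteq\Lambda$ and $\rho_\nu$ be given by Lemma \ref{lift}. Then $\fs_\nu+\fn=\Lambda$. The map $s\mapsto\rho_\nu(s)^{-1}s$ is a homomorphism $\exp\fs_\nu\to\tilde I_{\theta_\nu}$ that lifts the natural map to $J/N$. Indeed, its values commute with the matrices $\rho_\nu(s')$, so
$$\rho_\nu(s)^{-1}s\cdot\rho_\nu(s')^{-1}s'=\rho_\nu(s')^{-1}\rho_\nu(s)^{-1}ss'=\rho_\nu(ss')^{-1}ss'.$$

Consider the Lie lattice
$$\fS=\{(Y_1,\dots,Y_t)\in\fs_1\times\dots\times\fs_t\mid Y_1\equiv\dots\equiv Y_t\bmod\fn\}.$$
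It maps onto $\Lambda/\fn$ with kernel $\fR=\prod_\nu(\fs_\nu\cap\fn)$. By (\ref{nilp}), $\gamma_{n^2+1}(\fS)\subseteq p\fS+\fR$ and $[\fR,_{n^2}\fS]\subseteq p\fR$. So $\fS$ is $c$-potent, however large $t$ is. By Lemma \ref{lie}(1), $\exp\fS$ maps onto $J/N$ with kernel $\exp\fR$. For each $\nu$, this map lifts to a homomorphism $\sigma_\nu\colon\exp\fS\to\tilde I_{\theta_\nu}$ through the $\nu$th coordinate. The image $\sigma_\nu(\exp\fR)$ consists of scalars.

Choose a spanning set $Z_1,\dots,Z_u$ of $\fS$ in which $Z_l$ lifts $X_l+\fn$ for $l\le n^2$, and $Z_l\in\fR$ for $l>n^2$. Lift the cosets $x_iN,y_iN$ to elements $\hat x_i,\hat y_i\in\exp\fS$. By Lemma \ref{lie}(3),
$$\prod_i[\hat x_i,\hat y_i]=\prod_{l=1}^u[\exp Z_l,z_l]$$
for some $z_l\in\exp\fS$. Apply $\sigma_\nu$. The factors with $l>n^2$ become trivial. We obtain (\ref{goal}) for all $\nu$ at once, with $g_l'N$ the image of $z_l$ in $J/N$.
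\end{proof}

We call $\x$ a {\bf cycle} if $\prod_i[x_i,y_i]\in N$. For a cycle, let $\lambda_\x(\theta)$ be the scalar $\prod_i[\tilde x_i,\tilde y_i]$ if all entries of $\x$ fix $\theta$, and $0$ otherwise. This number does not depend on $r$. By Lemma \ref{comm},
\begin{equation}\label{cycle}
f_\x=\sum_{\theta\in\Irr(\bar N)}\theta(1)^{-2j}\lambda_\x(\theta)e_\theta .
\end{equation}
Put $j_0=n^2+2n$. In the next proof we use Hopf's formula for the Schur multiplier, as in \cite[Section 5]{J1}.

\begin{theorem}\label{bounded}
Let $p$ be large.
\begin{enumerate}
\item For every cycle $\x$, of any length, there is a cycle $\x'$ of length $j_0$ with $\lambda_\x=\lambda_{\x'}$ on $\Irr(\bar N)$.
\item There is $\cP$, depending only on $n$ and $\delta$, with the following property. Let $m=1$, let $K$ and $K'$ have the same residue field, and let $\tau_\cP(a)=\tau_\cP(a')$. Then $a$ and $a'$ give the same subgroup $\Gamma/N$ of $\GL_n(\F)$. For any $r$ and any cycle $\x$ in this subgroup, one $\x'$ in it satisfies (1) over both fields.
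\end{enumerate}
\end{theorem}
\begin{proof}
Let $H\le\Gamma/N$ be generated by the entries of $\x$, and let $H_p$ be a Sylow $p$-subgroup of $H$. The kernel of the action of $H$ on the sum of the composition factors of $\F^n$ is a normal $p$-subgroup. Kov\'acs and Robinson \cite{KR} proved that a finite completely reducible linear group of degree $n$ is generated by $\lfloor3n/2\rfloor$ elements. Hence $H=\langle H_p,z_1,\dots,z_{2n}\rangle$ for some $z_i\in H$.

By Hopf's formula, a cycle in $H$ defines a class in $H_2(H,\Z)$, and every class arises in this way. If $H$ fixes $\theta$, then $\lambda_\x(\theta)$ is the value on the class of $\x$ of
$$\alpha_\theta|_H\in H^2(H,\CC^*)=\Hom(H_2(H,\Z),\CC^*).$$
As $\alpha_\theta$ has $p$-power order, only the $p$-primary part of that class matters. This part lies in the image of $H_2(H_p,\Z)$, so it is represented by a cycle $\y$ in $H_p$. By appending pairs $(y,1)$ we may assume that all elements of $H_p$ occur in $\y$, and that $\y$ has length $j\ge n^2$. Then
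$$\lambda_\x=\lambda_{(z_1,1,\dots,z_{2n},1)}\,\lambda_\y,$$
since both sides vanish on the characters that are not fixed by $H$.

The preimage of $H_p$ in $\Gamma$ lies in some $P_h$. The element $f$ is central, so repeated use of Lemma \ref{shorten} gives a word $\y'$ of length $n^2$ with $f_\y=f_{\y'}f^{j-n^2}$. Comparing supports, we see that $\y'$ is a cycle. By (\ref{cycle}), $\lambda_\y=\lambda_{\y'}$. So $\x'=(z_1,1,\dots,z_{2n},1,\y')$ satisfies (1).

Now let $m=1$. Membership of an element of $\GL_n(\F)$ in $\Gamma/N$ is a definable condition. For words $\mathbf u,\mathbf u'$ in $\Gamma/N\le\GL_n(\F)$ of lengths $n^2+1$ and $n^2$, the condition $f_{\mathbf u}=f_{\mathbf u'}f$ is transferable in $(a,r,\mathbf u,\mathbf u')$. Choose $\cP$ for these two conditions. The choices of $z_i$, $\y$ and $h$ involve only $\x$ and the group $H\le\GL_n(\F)$. The word $\y'$ comes from $\y$ by a sequence of relations $f_{\mathbf u}=f_{\mathbf u'}f$, and each of these holds over $K$ if and only if it holds over $K'$. This proves (2).
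\end{proof}

\section{The general case}\label{final}
In this section $p$ is large. We use the following result from characteristic zero, which is the main step of \cite{SZ} (see \S1.2 there) and refines \cite[Section 6]{J1}.

\begin{theorem}\label{partial}
Let $A$ be a FAb compact $p$-adic analytic group, $A_0$ an open normal uniform subgroup and $A_0\le I\le A$. Consider the $\theta\in\Irr(A_0)$ that have stabilizer $I$ and whose cohomology class has a prescribed restriction to a Sylow $p$-subgroup of $I/A_0$. The sum of $\theta(1)^{-s}$ over these $\theta$ is rational in $p^{-s}$.
\end{theorem}

\begin{lemma}\label{Lx}
If $N=\Gamma^m$ is FAb, then for every cycle $\x$ the series
$$L_\x(s)=\sum_{\theta\in\Irr(N)}\lambda_\x(\theta)\theta(1)^{-s}$$
is a rational function in $q^{-s}$.
\end{lemma}
\begin{proof}
There are finitely many words of length $j_0$ in $\Gamma/N$. So one cycle $\x'$ satisfies Theorem \ref{bounded}(1) for infinitely many $r$, and then $\lambda_\x=\lambda_{\x'}$ on all of $\Irr(N)$. Thus we may assume that $\x$ has length $j_0$. By (\ref{cycle}),
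$$\sum_{\theta\in\Irr(\bar N),\ \theta(1)=q^k}\lambda_\x(\theta)=q^{2k(j_0-1)}|\bar N|\,(e_kf_\x)(1).$$
By Theorem \ref{idem} this is transferable in $(a,m,r,k,\x)$. So is the number of $\theta\in\Irr(\bar N)$ of degree $q^k$, and so is the condition of being a cycle.

By Lemma \ref{transfer}(1) there are $a^\sharp$ and a cycle $\x^\sharp$ over $K^\sharp$ for which all these numbers are the same as over $K$, for all $r$ and $k$. Letting $r\to\infty$, we see that $N^\sharp$ is FAb and that $L_\x=L_{\x^\sharp}$. Now $\lambda_{\x^\sharp}(\theta)$ depends only on $I_\theta$ and $\alpha_\theta$. The class $\alpha_\theta$ has $p$-power order, so it is determined by its restriction to a Sylow $p$-subgroup. Hence $L_{\x^\sharp}$ is a linear combination of the series of Theorem \ref{partial} for $(\Gamma^\sharp,N^\sharp)$. It is therefore rational in $p^{-s}$, and it is a power series in $q^{-s}$.
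\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $\Delta$ stabilizes a lattice in $K^n$, and conjugation by $\GL_n(K)$ does not change the degree of $G$. So we may assume that $\Delta$ is open in $\Gamma$. Choose $m$ with $N=\Gamma^m\le\Delta$, and put $Q=\Delta/N$.

Let $f_\Delta$ be the average of all commutators $[x,y]$ in $\Delta/\Gamma^r$. By Frobenius's formula and the definition of $f_\x$,
\begin{equation}\label{frob}
\sum_{\chi\in\Irr(\Delta/\Gamma^r)}\chi(1)^{-2j}e_\chi=f_\Delta^j=|Q|^{-2j}\sum_{\x\in Q^{2j}}f_\x .
\end{equation}
By Theorem \ref{idem} and \cite[Corollary 11.29]{Is}, each $\chi\in\Irr(\Delta)$ lies over characters of $N$ of some degree $q^k$, and $\chi(1)=dq^k$ for a divisor $d$ of $|Q|$. Let $c_{d,k}$ be the number of $\chi$ with given $d$ and $k$, and put $C_d(T)=\sum_kc_{d,k}T^k$.

Multiply (\ref{frob}) by $e_k$ and take the coefficient of $1$. Only cycles contribute on the right. Using (\ref{cycle}) and letting $r\to\infty$, we obtain
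$$\sum_{d\,\mid\,|Q|}d^{2-2j}C_d(q^{-s})=|Q|^{1-2j}\sum_{\x\in Q^{2j}\text{ a cycle}}L_\x(s)\qquad(j\ge1).$$
By Lemma \ref{Lx} the right-hand side is rational in $q^{-s}$ for every $j$. The numbers $d^{-2}$ are distinct, so we can solve this Vandermonde system for the $C_d$. Thus each $C_d$ is rational. It has integer coefficients, so it lies in $\Q(T)$. Finally,
$$\zeta_\Delta(s)=\sum_{d\,\mid\,|Q|}d^{-s}C_d(q^{-s}).$$
If $\Delta$ is a pro-$p$ group, every $d$ is a power of $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{semisimple}]
Let $G$ be semisimple of dimension at most $d$. The splitting field $K_1$ of a maximal $K$-torus is a Galois extension whose degree $e$ is bounded in terms of $d$. Over $K_1$, $G$ comes from one of finitely many Chevalley group schemes over $\Z$. Fix a closed embedding $\varrho$ of this scheme in some $\GL_{n_0}$. Restriction of scalars embeds $G$ in $\GL_{en_0}$ over $K$.

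Over $\bar K$ this representation is a direct sum of $e$ twists of $\varrho$ by automorphisms. Modulo inner ones there are finitely many automorphisms, and they are defined over $\Z$. So the image of $G$ is conjugate over $\bar K$ to a member of a finite list of groups defined over $\Z$. Hence it is cut out by equations of bounded degree. Since it is a smooth $K$-subgroup, these can be taken over $K$.

It remains to see that every compact open subgroup $U$ is FAb. For $p$ large in terms of $d$, the algebra $\Lie G$ is perfect. The sum of the spaces $(\Ad x-1)\Lie G$, $x\in U$, contains $[\Lie G,\Lie G]$, as we see by differentiating in $x$. So for suitable $x_1,\dots,x_t\in U$ the map $(y_i)\mapsto\prod_i[x_i,y_i]$ is a submersion at $(1,\dots,1)$. Hence $[U,U]$ is open. This applies to every open subgroup of $U$ as well.
\end{proof}

For Theorem \ref{main2} we need the following exact comparison. In it the bound on $p$ may also depend on the family $U$.

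\begin{theorem}\label{degrees}
Let $U$ be a definable family of normal subgroups of $\Gamma$ with $\Gamma^r\le U\le\Gamma^1$, whose parameters include $a$ and $r$. Then the multiset of character degrees of $\Gamma/U$ is a transferable function of the parameters.
\end{theorem}
\begin{proof}
Take $m=1$ and $Q=\Gamma/N$. The average $e_U$ of the elements of $U/\Gamma^r$ is a transferable central idempotent supported on $\bar N$. Multiply (\ref{frob}), with $\Delta=\Gamma$, by $e_U$ and take the coefficient of $1$. By (\ref{cycle}), for all $j\ge1$,
$$\sum_{\chi\in\Irr(\Gamma/U)}\chi(1)^{2-2j}=\frac{|\Gamma/\Gamma^r|}{|Q|^{2j}}\sum_{\x\in Q^{2j}\text{ a cycle}}\ \sum_kq^{2k(j_0-j)}(e_Ue_kf_{\x'})(1),$$
where $\x'$ is given by Theorem \ref{bounded}.

The numbers $|\Gamma/\Gamma^r|$ and $(e_Ue_kf_{\x'})(1)$, with $\x'$ a word of length $j_0$ in $Q\le\GL_n(\F)$, are transferable. Choose $\cP$ and $p_0$ for them and for Theorem \ref{bounded}(2). This choice does not involve $j$. For two tuples of parameters that agree in the sense of $\cP$, the group $Q$ is the same and we can use the same map $\x\mapsto\x'$. So the left-hand sides agree for all $j$. These power sums determine the degrees.
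\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Identify the two residue fields.

(1) After inverting finitely many primes, $\cG$ is a smooth closed subgroup scheme of some $\GL_n$. It is given by a tuple $a$ of integers, and by smoothness $\cG(\oo/\pi^r)=\Gamma/\Gamma^r$. For any $\cP$ and all large enough $p$, each integer $P(a)$ is zero or prime to $p$. So $\tau_\cP(a)$ is the same over both fields. Apply Theorem \ref{degrees} with $U=\Gamma^r$. The assertion on zeta functions follows by letting $r\to\infty$.

(2) Put $\Pi=\diag(\pi^{r_1},\dots,\pi^{r_n})$ and $r=\max_ir_i$. Let $G\le\GL_{2n}$ consist of the block diagonal matrices $\diag(g,g')$ with $g\Pi=\Pi g'$. This group has degree at most $1$, and $g$ identifies $\Gamma$ with the stabilizer of $\Pi\oo^n$ in $\GL_n(\oo)$.

By Nakayama's lemma $\Gamma$ maps onto $\Aut_\oo(\oo^n/\Pi\oo^n)$. The kernel $U$ is given by the definable condition $g\in1+\Pi\M_n(\oo)$. If $g=1+\Pi X$ then $g'=1+X\Pi$, so $\Gamma^r\le U\le\Gamma^1$.

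All parameters in $K$ belong to $\{0,\pm1,\pm\pi^{r_1},\dots,\pm\pi^{r_n}\}$. The value at these parameters of a polynomial $P\in\cP$ is $\sum_ic_i\pi^i$, where the integers $c_i$ do not depend on the field. Each $|c_i|$ is at most the sum of the absolute values of the coefficients of $P$. For $p$ larger than these sums, $\tau_\cP$ is determined by the first non-zero $c_i$ and its index. So it is the same over both fields, whatever the $r_i$ are. Theorem \ref{degrees} completes the proof.
\end{proof}

\end{document}
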